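\documentclass[11pt,fleqn,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{{\rm d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\par\noindent{\LARGE\bf
Classification and Lax representations\\
of integrable dispersionless systems\\
with irreducible dispersion curves\par}

\vspace{8mm}\par\noindent\hspace*{10mm}\parbox{140mm}{\small
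For any number of unknown functions, we classify the systems of hydrodynamic type in three independent variables that have an irreducible dispersion curve and are integrable by hydrodynamic reductions. The classification covers all such determined systems and a wide class of overdetermined ones. Up to point transformations, the integrable systems with a given symbol at a point correspond bijectively to the elements of an explicit finite-dimensional vector space. It consists of kernels on the dispersion curve with at most a double pole on the diagonal. In particular, an integrable system is determined by the values and the first derivatives of its coefficients at one point. We also prove that a determined system with irreducible dispersion curve that is not equivalent to one with constant coefficients is integrable if and only if it has a dispersionless Lax representation. The dispersionless Nizhnik system corresponds to one point of a twelve-dimensional space of kernels.
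}\par\vspace{4mm}

\section{Introduction}

Exact solutions of a nonlinear equation in three independent variables are usually found by reducing it to equations in fewer variables. For the dispersionless Nizhnik equation
\begin{gather}\label{eq:dN}
\varphi_{txy}=(\varphi_{xx}\varphi_{xy})_x+(\varphi_{xy}\varphi_{yy})_y,
\end{gather}
the reductions generated by Lie symmetries were classified by Vinnichenko, Boyko and Popovych~\cite{VBP}, see also~\cite{VBP2}. One of them leads to the inviscid Burgers equation and includes simple waves. Several others were integrated with the help of the nonlinear Lax representation
\begin{gather}\label{eq:dNLax}
\psi_t=\frac13\left(\psi_x^3-\frac{\varphi_{xy}^3}{\psi_x^3}\right)+\varphi_{xx}\psi_x-\frac{\varphi_{xy}\varphi_{yy}}{\psi_x},\quad
\psi_y=-\frac{\varphi_{xy}}{\psi_x}.
\end{gather}
The equation~\eqref{eq:dN} has a much larger supply of reductions, which describe interactions of arbitrarily many simple waves. This raises two questions. Which equations have such reductions, and how is this property related to Lax representations?

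We answer these questions for systems of hydrodynamic type
\begin{gather}\label{eq:System}
A^t(u)u_t+A^x(u)u_x+A^y(u)u_y=0
\end{gather}
with irreducible dispersion curves. Here $u=(u^1,\dots,u^n)$, and the coefficients are $m\times n$ matrices. An $N$-component \emph{hydrodynamic reduction} of~\eqref{eq:System} consists of a map $u=u(R^1,\dots,R^N)$ and two commuting diagonal systems
\begin{gather}\label{eq:Diagonal}
R^i_t=\lambda^i(R)R^i_x,\quad R^i_y=\mu^i(R)R^i_x
\end{gather}
whose common solutions are mapped to solutions of~\eqref{eq:System}. Building on the work of Gibbons and Tsarev~\cite{GT}, Ferapontov and Khusnutdinova~\cite{FK1} called a system \emph{integrable} if, for each~$N$, its $N$-component reductions depend on $N$ arbitrary functions of one variable.

Integrable systems have so far been classified class by class, by computing the integrability conditions and checking their involutivity. This was done for two-component systems~\cite{FK2,O1}, for quasilinear second-order equations~\cite{BFT}, for equations of Hirota type~\cite{FHK} and for pairs of first-order equations~\cite{DFKN}. In these four classes the dispersion curve is a conic. For curves of higher degree there are a necessary condition~\cite{FK3}, results for systems of special form, e.g.,~\cite{XFP}, and large families of examples, which come from the universal Whitham hierarchy~\cite{Kr,O3} and its hypergeometric generalizations~\cite{O2,OS1,OS3}. A geometric reformulation of integrability was given in~\cite{Ca}. The general classification problem was posed by Odesskii and Sokolov \cite[Section~4]{OS2}, see also~\cite{OS3}. The equivalence of integrability to the existence of a Lax representation was proved for $m=n=2$ in~\cite{FK2}, and its extension to any number of components was conjectured in~\cite{FK3}.

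Our main result is Theorem~\ref{thm:Main}. It establishes a bijection between the integrable systems with a fixed symbol at a point and a vector space of kernels on the dispersion curve. There are no restrictions on~$n$ or on the genus and the singularities of the curve, and linearly degenerate systems are included. Theorem~\ref{thm:Lax} proves the conjecture from~\cite{FK3} for all determined systems~\eqref{eq:System} with irreducible dispersion curves. No computer algebra is used.

The class of systems is defined in Section~\ref{sec:Systems}, and the integrability conditions are recalled in Section~\ref{sec:Reductions}. In Section~\ref{sec:Kernel}, we state the classification and show that the kernel of an integrable system belongs to the required space. We prove in Section~\ref{sec:Uniqueness} that the kernel determines the system, and in Section~\ref{sec:Existence} that every kernel occurs. Section~\ref{sec:Lax} deals with Lax representations, and Section~\ref{sec:Examples} with particular classes and the equation~\eqref{eq:dN}.

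\section{Irreducible systems}\label{sec:Systems}

We work in the holomorphic category, which covers real analytic systems by complexification. A system is regarded as a germ at $u=0$. It is defined on a polydisc~$U$, which we shrink whenever necessary. For a covector $\xi=(\xi^t,\xi^x,\xi^y)$, put
\[
A(u,\xi):=\xi^tA^t(u)+\xi^xA^x(u)+\xi^yA^y(u),\quad A(\xi):=A(0,\xi).
\]
We call $A(\xi)$ the \emph{symbol}. Two systems are \emph{equivalent} if
$A(u,\xi)=\Lambda(u)\tilde A(\Phi(u),\xi)\Phi'(u)$,
where $\Phi(0)=0$ and the matrices $\Lambda(0)$ and $\Phi'(0)$ are invertible. The equivalence is \emph{strict} if both are identity matrices. Any equivalence is the composition of a strict one and a constant linear one.

\begin{definition}\label{def:Irreducible}
The system~\eqref{eq:System} is \emph{irreducible} if the following holds.
\begin{itemize}\itemsep=0ex
\item[(I1)] There is a form $P(u,\xi)$ of degree $d\geqslant2$ in~$\xi$ such that $P(0,\cdot)$ is irreducible and $\ker A(u,\xi)\ne0$ on the \emph{dispersion curve} $\Gamma_u=\{P(u,\xi)=0\}\subset\PP^2$. We write $\Gamma:=\Gamma_0$.
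\item[(I2)] The cokernel~$L$ of $A(\xi)^{\mathsf T}\colon\cO_{\PP^2}(-1)^m\to\cO_{\PP^2}^n$ is a torsion-free $\cO_\Gamma$-module of rank one with $H^1(L(-1))=0$. The map $\CC^n\to H^0(L)$ is bijective, and the rows of $A(\xi)$ form a basis of the kernel of the multiplication $H^0(L)\otimes H^0(\cO_{\PP^2}(1))\to H^0(L(1))$.
\end{itemize}
\end{definition}

Then $H^1(L(k))=0$ and $\dim H^0(L(k))=n+kd$ for $k\geqslant-1$, so $n\geqslant d$. The multiplication in~(I2) is surjective by the Castelnuovo--Mumford lemma \cite[Lecture~14]{Mu}, so $m=2n-d$.

A \emph{determined} system, i.e., one with $m=n\geqslant2$, is irreducible as soon as $\det A(\xi)$ is an irreducible polynomial. Indeed, take $P=\det A$. The exact sequence
\begin{gather}\label{eq:Resolution}
0\to\cO_{\PP^2}(-1)^n\to\cO_{\PP^2}^n\to L\to0
\end{gather}
gives~(I2) and, in addition, $H^0(L(-1))=0$, cf.~\cite{Be}. The overdetermined systems associated with the equations studied in~\cite{BFT}, \cite{DFKN} and~\cite{FHK} are irreducible with $d=2$ and $n=3$, $4$ and~$5$, respectively. All systems below are assumed to be irreducible.

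The fibre of~$L$ at~$\xi$ is dual to $\ker A(\xi)$, and $L$ is invertible at smooth points of~$\Gamma$. Near such a point we can thus choose a coordinate~$p$ on~$\Gamma_u$, a covector $\xi(p,u)$ representing the point~$p$, and a vector $g(p,u)$ spanning $\ker A(u,\xi(p,u))$. We call $(\xi,g)$ a \emph{frame} and usually omit the argument~$u$. At $u=0$, a frame trivializes $\cO_\Gamma(1)$ and~$L$, and the components of~$g$ represent the basis sections of~$L$. Denote by~$\ell_q$ the tangent line to~$\Gamma$ at~$q$.

\begin{lemma}\label{lem:Symbol}
Let $u=0$, let $q$ be a smooth point of~$\Gamma$, and let $z\in\PP^2\setminus\{q\}$.

{\rm(i)} $A(z)g(q)\ne0$.

{\rm(ii)} If $z\notin\ell_q$, then $A(z)g(q)\notin\mathop{\rm im}A(\xi(q))$.

{\rm(iii)} When $q$ runs through any disc in~$\Gamma$, the vectors $g(q)$ span~$\CC^n$, and the tensors $\xi(q)\otimes g(q)$ span the $(n+d)$-dimensional space annihilated by the rows of the symbol.
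\end{lemma}

\begin{proof}
If (i) fails, then $g(q)$ lies in the kernel of the symbol along the line through $q$ and~$z$, and so this line is contained in~$\Gamma$. If $A(z)g(q)=-A(\xi(q))s$, then $A(\xi(q)+\varepsilon z)(g(q)+\varepsilon s)=0$ modulo~$\varepsilon^2$. Hence $L$ has the quotient $\CC[\varepsilon]/(\varepsilon^2)$ over the point $\xi(q)+\varepsilon z$. Since $P(0,\cdot)$ annihilates~$L$, it follows that $z\in\ell_q$. Item (iii) follows from~(I2), because a section of $L$ or of $L(1)$ that vanishes on a disc is zero.
\end{proof}

Near a generic point there is the \emph{affine frame}, in which $\xi^x=1$, $\xi^y=p$ and $g^1=1$. By Lemma~\ref{lem:Symbol}(ii), the equation $A(u,\xi)g=0$ has injective linearization with respect to $(\xi^t,g^2,\dots,g^n)$. Therefore, the affine frame is the only solution of this equation with the given value at $u=0$, even among formal series, and its $k$-jet at $u=0$ is determined by the $k$-jet of~$A$.

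\section{Hydrodynamic reductions}\label{sec:Reductions}

This section contains known material~\cite{FK1,O3,OS3} in the form that we need. By $\p_g$ we denote the derivative with respect to~$u$ along a vector~$g$, with the coordinates of points of the curve kept fixed. For a generic pair $(q,p)$, the covectors $\xi(p)$, $\xi'(p):=\p_p\xi(p)$ and $\xi(q)$ form a basis. Hence the equation
\begin{gather}\label{eq:fab}
\p_{g(q)}\xi(p)+f(q,p)\xi'(p)+a(q,p)\xi(p)=b(q,p)\xi(q)
\end{gather}
defines meromorphic functions $f$, $a$ and~$b$ of $(q,p,u)$. In the affine frame, $a=b$ and $f=(q-p)b$. Differentiating the identity $P(u,\xi(p))=0$, we obtain
\begin{gather}\label{eq:b}
b(q,p)=-\frac{(\p_{g(q)}P)(u,\xi(p))}{P_\xi(u,\xi(p))\cdot\xi(q)}.
\end{gather}
For points $q_1,\dots,q_N$ of~$\Gamma_u$, write $\xi_i=\xi(q_i)$, $g_i=g(q_i)$, $f_{ji}=f(q_j,q_i)$, etc., and put
\[
D_j:=\p_{g_j}+\sum_{i\ne j}f_{ji}\p_{q_i},\qquad \p_j:=\p/\p R^j.
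\]
Consider a reduction with $\p_iu\ne0$ for all~$i$. Each point $q_i=(\lambda^i:1:\mu^i)$ lies on~$\Gamma_u$, and the commutativity of the systems~\eqref{eq:Diagonal} means that $\p_j\xi_i\in\langle\xi_i,\xi_j\rangle$ for $j\ne i$. For generic~$q_i$, reductions are thus the solutions of the system
\begin{gather}\label{eq:GT}
\p_ju=w_jg_j,\quad \p_jq_i=w_jf_{ji},\quad j\ne i,
\end{gather}
with additional unknowns $w_j\ne0$.

\begin{lemma}\label{lem:Conditions}
The following properties are equivalent, and a system having them is called integrable.

{\rm(a)} Three-component reductions with $w_1w_2w_3\ne0$ pass through all points of a nonempty open set of tuples $(u,q_1,q_2,q_3)$.

{\rm(b)} There is a function $c(q,p)$, depending also on~$u$, such that each of the expressions
\[
{\rm(C1)}\ \ S_{12}:=D_1g_2+c_{12}g_2,\qquad
{\rm(C2)}\ \ D_1f_{23}+c_{12}f_{23},\qquad
{\rm(C3)}\ \ D_1c_{23}+c_{12}c_{23}
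\]
is symmetric in the indices $1$ and~$2$.

{\rm(c)} For each~$N$ and near a generic tuple, there is a reduction in which $q_i$ and~$w_i$ are arbitrarily prescribed on the $R^i$-axis, $i=1,\dots,N$.

It suffices to verify {\rm(b)} in one frame on one open set.
\end{lemma}

\begin{proof}
Assume (a). The equality $\p_1\p_2u=\p_2\p_1u$ shows that $D_1g_2-D_2g_1\in\langle g_1,g_2\rangle$. Since $g_1$ and~$g_2$ are generically independent, this defines~$c$ satisfying~(C1), and
\begin{gather}\label{eq:GTw}
\p_jw_i=c_{ji}w_jw_i,\quad j\ne i.
\end{gather}
The cross-differentiation of $q_3$ and $\ln w_3$ gives (C2) and~(C3). The tuples of smooth points form a connected manifold, on which all our functions, taken in the affine frame, are meromorphic. Hence the identities hold everywhere.

Assume (b). In the system \eqref{eq:GT}, \eqref{eq:GTw}, the cross-differentiation of two prescribed derivatives of an unknown involves only prescribed derivatives and gives an identity. By Darboux's theorem \cite[Livre~III, Chapitre~I]{Da}, such a system has a unique solution in which each unknown takes arbitrary values along the axes of those variables for which its derivative is not prescribed. This gives~(c), and (c) implies~(a). The last claim holds because (a) does not involve a frame.
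\end{proof}

Modulo reparameterizations of the~$R^i$, item~(c) leaves $N$ arbitrary functions, as required in~\cite{FK1}.

Put $\Omega:=[D_1,D_2]+c_{12}D_2-c_{21}D_1$. The conditions (C1) and~(C2) read $\Omega u=0$ and $\Omega q_3=0$, and so they imply $\Omega\xi_3=0$. We expand this equality using $D_j\xi_i=b_{ji}\xi_j-a_{ji}\xi_i$ and take the coefficient of~$\xi_2$:
\begin{gather}\label{eq:Rauch}
D_1b_{23}+(c_{12}-a_{12}+a_{13})b_{23}=b_{21}b_{13}.
\end{gather}
This is an analogue of Rauch's variational formula. Next, computing $\p_3\p_1\p_2u$ shows that
\begin{gather}\label{eq:Third}
D_3S_{12}+(c_{31}+c_{32})S_{12}\quad\mbox{is symmetric in}\quad 1,2,3
\end{gather}
for an integrable system. Finally, we apply $D_1$ to $A(u,\xi_2)g_2=0$ and $D_2$ to $A(u,\xi_1)g_1=0$ and use~(C1). With $S:=S_{12}$, this gives
\begin{gather}
A(u,\xi_2)S+(\p_{g_1}A)(u,\xi_2)g_2+b_{12}A(u,\xi_1)g_2=0,\label{eq:S1}\\
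A(u,\xi_1)S+(\p_{g_2}A)(u,\xi_1)g_1+b_{21}A(u,\xi_2)g_1=0.\label{eq:S2}
\end{gather}

The following computation is taken from \cite[Proposition~4.1]{O3}.

\begin{lemma}\label{lem:Pole}
Let $f=\sigma v$, where $\sigma$ is a constant and $v(q,p)-(q-p)^{-1}$ is holomorphic in $(q,p,u)$. Then the principal part of
\begin{gather}\label{eq:Defect}
D_1v_{23}+c_{12}v_{23}-D_2v_{13}-c_{21}v_{13}
\end{gather}
at $q_3=q_2$ equals $(c_{12}-2\p_{q_2}f_{12})/(q_2-q_3)$. If $c=2\p_pf$, then {\rm(C2)} implies {\rm(C3)}.
\end{lemma}

\begin{proof}
The singular terms are $(f_{13}-f_{12})(q_2-q_3)^{-2}+(c_{12}-\p_{q_3}f_{13})(q_2-q_3)^{-1}$. For the second claim, differentiate (C2) with respect to~$q_3$. The additional term $\p_{q_3}f_{13}\,\p_{q_3}f_{23}$ is symmetric.
\end{proof}

\section{Classification of integrable systems}\label{sec:Kernel}

By~\eqref{eq:b}, the value of~$b$ at $u=0$ is a rational section of $L(-1)\boxtimes\cO_\Gamma(1)$ on $\Gamma\times\Gamma$ that does not depend on the frame. We call it the \emph{interaction kernel} of the system. It depends only on the 1-jet of~$A$ at $u=0$, and it is preserved by strict equivalences.

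The rational functions~$r$ with $rL\subset L$ form a sheaf of rings that is finite over~$\cO_\Gamma$. It is the structure sheaf of a partial normalization~$X$ of~$\Gamma$. We regard $L$ as a sheaf on~$X$ and denote by~$M$ the pullback of $\cO_\Gamma(1)$ to~$X$.

\begin{definition}\label{def:Kernels}
The space~$\cB$ associated with a symbol consists of the rational sections~$b$ of $L(-1)\boxtimes M$ on $X\times X$ that have a pole of order at most two on the diagonal and satisfy, for all but finitely many~$q$, the conditions
\[
{\rm(K1)}\ \ b(\cdot,q)\in H^0\big(X\setminus\{q\},L(-1)\big),\qquad
{\rm(K2)}\ \ b(q,\cdot)\in H^0\big(X\setminus\{q\},M\big).
\]
\end{definition}

If $X$ is smooth, then $\cB=H^0\big(X\times X,(L(-1)\boxtimes M)(2\Delta)\big)$, where $\Delta$ is the diagonal. In general, $\cB$ embeds into a space of this form on the normalization and is thus finite-dimensional.

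\begin{theorem}\label{thm:Main}
Let $A(\xi)$ be a symbol satisfying {\rm(I2)} for an irreducible curve~$\Gamma$ of degree $d\geqslant2$, for example, an $n\times n$ matrix of linear forms with irreducible determinant, $n\geqslant2$. The interaction kernel defines a bijection from the set of strict equivalence classes of irreducible integrable systems with this symbol onto the vector space~$\cB$.
\end{theorem}

The zero kernel corresponds to the system with constant coefficients. The theorem is the union of Lemmas~\ref{lem:Necessity}, \ref{lem:Uniqueness} and~\ref{lem:Existence}.

\begin{lemma}\label{lem:Necessity}
The interaction kernel of an integrable system belongs to~$\cB$.
\end{lemma}

\begin{proof}
Set $u=0$. By Lemma~\ref{lem:Symbol}(i), the equations \eqref{eq:S1} and~\eqref{eq:S2} determine~$S$ uniquely, so $S$ is rational. Fix a generic point $q=q_1$. The line~$\ell_q$ meets~$\Gamma$ only at smooth points, with multiplicity two at~$q$ and transversally elsewhere. By~\eqref{eq:b}, the pole of~$b$ on the diagonal has order at most two, and $b(\cdot,q)$ is a section of $L(-1)$ outside~$\ell_q$.

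We check (K2) at a point $z\in\Gamma\setminus\{q\}$. If $z\in\ell_q$, then $q\notin\ell_z$, and the claim follows from~\eqref{eq:b}. Let $z\notin\ell_q$. We view \eqref{eq:S1} and~\eqref{eq:S2} as identities between rational sections in the variable~$q_2$. The last two terms in~\eqref{eq:S2} have entries in the stalk~$L_z$. Since $\ker A(\xi_1)=\langle g_1\rangle$, we have $S=S^0+\lambda g_1$, where $S^0$ has entries in~$L_z$ and $\lambda$ is a rational section of~$L$. Now \eqref{eq:S1} shows that
\[
\lambda A(\xi_2)g_1+b_{12}A(\xi_1)g_2\quad\mbox{has entries in}\quad L(1)_z.
\]
By Lemma~\ref{lem:Symbol}(ii), there is a row~$l$ with $lA(\xi_1)=0$ and $lA(z)g_1\ne0$. Multiplying by~$l$, we get $\lambda\in L_z$. Hence the entries of $b_{12}A(\xi_1)g_2$ belong to $L(1)_z$. The entries of $A(\xi_1)g_2$ span the space of sections of~$L$ that vanish at~$q$. Since $g_1\notin\ker A(z)$, these sections span the fibre of~$L$ at~$z$, and by Nakayama's lemma they generate~$L_z$. Therefore, $b(q,\cdot)L_z\subset L(1)_z$, which is~(K2).

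It follows that a polar curve of~$b$ in the product of the smooth loci is either the diagonal or of the form $\{q\}\times\Gamma$. The latter is excluded by~\eqref{eq:b}, because the tangent lines of~$\Gamma$ do not all pass through one point. Thus $b(\cdot,q)$ is also regular at the points of $\ell_q\cap\Gamma$ other than~$q$, which gives~(K1).
\end{proof}

\section{Uniqueness of system with given kernel}\label{sec:Uniqueness}

\begin{lemma}\label{lem:Uniqueness}
Integrable systems $A$ and~$\tilde A$ with the same symbol and the same interaction kernel are strictly equivalent.
\end{lemma}

\begin{proof}
Suppose that $\tilde A-A=O(|u|^{k+1})$ for some $k\geqslant0$. We show how to increase~$k$. In affine frames, $\xi$ and~$g$ for the two systems differ by $O(|u|^{k+1})$, and hence $f$, $a$, $b$, $c$ and~$S$ differ by $O(|u|^k)$. Denote by $\delta A$ and $\delta g$ the terms of degree $k+1$ in the corresponding differences, and by $\delta f$, $\delta b$, $\delta c$ and $\delta S$ the terms of degree~$k$. In steps 1--3, the quantities without~$\delta$ are evaluated at $u=0$.

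\medskip\noindent{\bf 1.} \emph{We have $\delta b=\delta f=0$.}
For $k=0$, the equality $\delta b=0$ is the hypothesis. For $k\geqslant1$, the terms of degree $k-1$ in the difference of the two equations~\eqref{eq:Rauch} give $\p_{g_1}\delta b_{23}=0$. The vectors~$g_1$ span~$\CC^n$, so $\delta b=0$. Then $\delta f=(q-p)\delta b=0$. The definition of~$S$ and the equations \eqref{eq:S1} and~\eqref{eq:S2} now yield
\begin{gather}
\delta S=\p_{g_1}\delta g_2+\delta c_{12}g_2=\p_{g_2}\delta g_1+\delta c_{21}g_1,\label{eq:dS0}\\
A(\xi_2)\delta S+(\p_{g_1}\delta A)(\xi_2)g_2=0,\quad
A(\xi_1)\delta S+(\p_{g_2}\delta A)(\xi_1)g_1=0.\label{eq:dS}
\end{gather}

\noindent{\bf 2.} \emph{We have $\delta S=Y(g_1,g_2)$, where $Y(u)$ is a symmetric bilinear map $\CC^n\times\CC^n\to\CC^n$.}
Fix a generic~$q_1$. By~\eqref{eq:dS}, the entries of~$\delta S$ are rational sections of~$L$ in the variable~$q_2$. Let $z\ne q_1$. The second equation in~\eqref{eq:dS} gives $\delta S=S^0+\lambda g_1$, where $S^0$ has entries in~$L_z$. The first equation and Lemma~\ref{lem:Symbol}(i) then give $\lambda\in L_z$. Near $q_2=q_1$ we use the consequence
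\[
\delta c_{12}\,g_1\wedge g_2=g_1\wedge(\p_{g_2}\delta g_1-\p_{g_1}\delta g_2)
\]
of~\eqref{eq:dS0}. Its right-hand side vanishes at $q_2=q_1$, and $g_1\wedge g_2$ has a simple zero there. Hence $\delta c_{12}$ and~$\delta S$ are regular at~$q_1$. Thus the entries of~$\delta S$ belong to $H^0(L)$, i.e., $\delta S$ is linear in~$g_2$. By symmetry, it is bilinear in $(g_1,g_2)$.

\medskip\noindent{\bf 3.} \emph{The term $\delta A$ can be removed.}
For $k\geqslant1$, the terms of degree $k-1$ in~\eqref{eq:Third} show that $\p_{g_3}Y(g_1,g_2)$ is totally symmetric. Hence $Y$ is the second differential of a homogeneous polynomial map~$\Psi(u)$ of degree $k+2$. For $k=0$ this is obvious. The first equation in~\eqref{eq:dS} becomes
\[
\p_{g_1}\big(A(\xi_2)\Psi'(u)+\delta A(u,\xi_2)\big)g_2=0.
\]
By homogeneity, we may omit~$\p_{g_1}$. Lemma~\ref{lem:Symbol}(iii) then gives $A(\xi)\Psi'+\delta A=\Theta A(\xi)$, where the matrix~$\Theta(u)$ is homogeneous of degree $k+1$. The system
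$(I-\Theta)\tilde A(u+\Psi,\xi)(I+\Psi')$
is strictly equivalent to~$\tilde A$ and differs from~$A$ by $O(|u|^{k+2})$.

\medskip\noindent{\bf 4.} \emph{Convergence.}
By induction, we obtain a formal strict equivalence $(\Phi,\Lambda)$. Fix the affine coordinates of generic points $q_0,\dots,q_n$, so that any $n$ of the vectors $g_0,\dots,g_n$ are independent. Rescale the vector fields $g_1,\dots,g_n$ on~$U$ so that their sum is~$g_0$, and let $\vartheta^1,\dots,\vartheta^n$ be the dual coframe. Define $\tilde\vartheta^i$ in the same way for~$\tilde A$. By the formal uniqueness of affine frames, $\Phi$ maps each line field $\langle g_i\rangle$ to $\langle\tilde g_i\rangle$. Therefore,
\[
\Phi^*\tilde\vartheta^i={\rm e}^\rho\vartheta^i,\qquad
\dd\rho\wedge\vartheta^i={\rm e}^{-\rho}\Phi^*\dd\tilde\vartheta^i-\dd\vartheta^i,\quad i=1,\dots,n,
\]
for a single formal series~$\rho$. Since $n\geqslant2$, these equations express all first derivatives of $\Phi$ and~$\rho$ as holomorphic functions of $(u,\Phi,\rho)$. On the lines through the origin they become ordinary differential equations with holomorphic parameters, so $\Phi$ converges. Then $\Lambda$ converges as well, because the rows of~$\tilde A$ are linearly independent.
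\end{proof}

\section{Construction of system with given kernel}\label{sec:Existence}

\begin{lemma}\label{lem:Existence}
Each $b\in\cB$ is the interaction kernel of an irreducible integrable system with the given symbol.
\end{lemma}

The proof occupies this section. The unknowns~$u$ will be the parameters of a deformation of~$X$ obtained by regluing $n$ discs. This is a version of the classical Schiffer variation, cf.~\cite{Ko}. The deformation theory of smooth curves was used to construct Gibbons--Tsarev systems in~\cite{O3}. Here the role of vector fields on the curve is played by a sheaf of Lie algebras defined by~$b$.

We use two standard facts. First, let $K$ be the dualizing sheaf of~$X$. Its sections are meromorphic differentials on the normalization, and their residues over each point of~$X$ sum to zero. For a torsion-free sheaf~$\mathcal F$, the space $H^i(\mathcal Hom(\mathcal F,K))$ is dual to $H^{1-i}(\mathcal F)$ \cite{AK}. Second, in a flat family of coherent sheaves on compact curves the Euler characteristic~$\chi$ is constant. If $H^1$ vanishes for one member, then it vanishes for the nearby members, and their spaces~$H^0$ form a holomorphic vector bundle \cite[Chapter~10]{GR}.

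\subsection{Differential operator defined by kernel}

We call a point $q\in X$ \emph{ordinary} if it is a smooth point of~$\Gamma$ for which (K1) and~(K2) hold. Put
\[
\cT:=\mathcal Hom(L,K),\quad \cN:=\cT\otimes M=\mathcal Hom(L(-1),K).
\]
Near ordinary points, a frame and the differential~$\dd p$ trivialize all these sheaves. Write
\[
b(q,p)=\frac{\sigma(p)}{(q-p)^2}+\frac{\gamma(p)}{q-p}+O(1),\qquad
\nabla\nu(p):=\mathop{\rm res}_{q=p}\nu(q)b(q,p)=\sigma\nu'+\gamma\nu
\]
for a local section~$\nu$ of~$\cN$. Let $W\subset X$ be an open set bounded by circles of ordinary points, and let $\nu$ be a section of~$\cN$ near its closure. By (K1) and the residue theorem, for ordinary~$p$ we have
\begin{gather}\label{eq:Cauchy}
\frac1{2\pi i}\oint_{\p W}\nu\,b(\cdot,p)=
\begin{cases}\nabla\nu(p)&\mbox{if}\ p\in W,\\0&\mbox{if}\ p\notin\overline W.\end{cases}
\end{gather}
By (K2), the left-hand side is a section of~$M$ over the entire set~$W$. Hence $\nabla$ maps $\cN$ to~$M$ at all points of~$X$, including the singular ones.

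A section~$v$ of~$\cT$ acts on sections $\nu$ of~$\cN$, $\omega$ of~$M$ and $w$ of~$\cT$ by
\[
\cL_v\nu:=v\nabla\nu,\quad \cL_v\omega:=\nabla(v\omega),\quad \cL_vw:=[v,w]:=\sigma(vw'-wv').
\]
The identity $[v,w]\omega=v\nabla(w\omega)-w\nabla(v\omega)$ shows that $[v,w]$ is well defined and is a section of~$\cT$ at singular points as well. It is also the Leibniz rule for the product $\cT\otimes M\to\cN$. The three actions have the same leading part $\sigma v\p_p$, and $\cL_v\nabla=\nabla\cL_v$.

\subsection{Deformation of curve}

Choose ordinary points $z_1,\dots,z_n$ and frames near them such that $g(z_1),\dots,g(z_n)$ is a basis of~$\CC^n$. After a linear change of~$u$, it is the standard basis. Put $Q:=z_1+\dots+z_n$. Then $H^0(L(-Q))=0$ and $\chi(L(-Q))=0$, so that, by duality,
\begin{gather}\label{eq:Acyclic}
H^0(\cT(Q))=H^1(\cT(Q))=0.
\end{gather}
Let $\zeta_i$ be the local coordinate centred at~$z_i$. Let $C_i$ be a small positively oriented circle around~$z_i$, and put $C:=\bigcup_iC_i$. Denote by~$\tau_i$ the meromorphic section $-1/\zeta_i$ of~$\cT$ near the $i$th disc. For $g\in\CC^n$, let $\tau^g$ be equal to $g^i\tau_i$ near the $i$th disc (no summation). For small~$u$, define near each~$C_i$ the operators
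\[
E_u:=\exp(u^i\cL_{\tau_i}),\qquad
H_u\omega:=\int_0^{u^i}\tau_i\exp(s\cL_{\tau_i})\,\omega\,\dd s.
\]
The operator~$E_u$ is the composition with the flow of $\sigma\tau_i\p_{\zeta_i}$ followed by the multiplication by a nonvanishing function. It preserves products, brackets, the operator~$\nabla$ and the sections~$\tau^g$. The operator~$H_u$ maps sections of~$M$ to sections of~$\cN$. The definitions give
\begin{gather}\label{eq:Homotopy}
\nabla H_u=E_u-1,\quad H_u\nabla=E_u-1,\quad \p_gE_u=E_u\cL_{\tau^g},\quad \p_gH_u=\tau^gE_u.
\end{gather}

We cut the discs out of~$X$ and glue them back along annuli by the above flows, gluing the sheaves by~$E_u$. This gives a proper flat family of irreducible curves~$X_u$ with flat families of sheaves $M_u$ and~$\cT_u$. A section over~$X_u$ is a pair $s=(s^-,s^+)$, where $s^-$ is defined near the closed exterior of~$C$, $s^+$ is defined near the closed discs, and $s^-=E_us^+$ near~$C$. At points of the exterior we identify $s$ with~$s^-$.

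For a section~$\nu$ of~$\cN$ near~$C$, denote by $B^+\nu$ and $B^-\nu$ the integral $\frac1{2\pi i}\oint_C\nu\,b(\cdot,p)$ for $p$ inside and outside~$C$, respectively. Both are sections of~$M$ that continue across~$C$, and $B^+\nu-B^-\nu=\nabla\nu$ by~\eqref{eq:Cauchy}. Let $\omega$ be a section of~$M_u$, possibly with poles at ordinary points of the exterior. By the first identity in~\eqref{eq:Homotopy}, the two expressions
\[
J_u\omega:=\omega^\pm+B^\pm H_u\omega^+
\]
agree near~$C$. They define a section of~$M$ over~$X$ with the same principal parts as~$\omega$.

\emph{For small~$u$, the map~$J_u$ is injective and maps $H^0(M_u)$ onto $H^0(M)$.}
Indeed, take an effective divisor~$Z$ of ordinary exterior points with $H^1(M(Z))=0$. The maps $J_u\colon H^0(M_u(Z))\to H^0(M(Z))$ form a morphism of vector bundles that is the identity at $u=0$. They are thus bijective for small~$u$, and both claims follow from the preservation of principal parts.

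\subsection{Frame of deformed curve}

The components of~$\xi$ are sections of~$M$, and we put $\xi(\cdot,u):=J_u^{-1}\xi$. Fix a small disc~$O$ of ordinary points in the exterior. Rescaling the frame on~$O$, we can assume that either $\sigma=0$, or $\sigma=1$ and $\gamma=0$ there. By~\eqref{eq:Acyclic}, for $q\in O$ there is a unique section $v(q,\cdot)$ of $\cT_u(Q+q)$ with
\[
v(q,p)=\frac1{q-p}+O(1),
\]
and it is holomorphic in $(q,u)$. Define $g=g(q,u)\in\CC^n$ by the condition that $\hat v:=v^++\tau^g$ has no poles in the discs. At $u=0$, the residue theorem for $vs$ with $s\in H^0(L)$ gives $s(q)=\sum_ig^is(z_i)$. Hence $g(q,0)$ is the original vector~$g(q)$.

Fix~$q$ and put
\[
\eta^-:=\p_g\xi^-+\nabla(v^-\xi^-),\quad \eta^+:=\p_g\xi^++\nabla(\hat v\xi^+).
\]
By~\eqref{eq:Homotopy}, $\eta^-=E_u\eta^+$. Thus the components of~$\eta$ are sections of~$M_u$ with poles only at~$q$. The same identities give
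\begin{gather}\label{eq:Key}
H_u\eta^+=H_u\p_g\xi^++(v^-+\tau^g)\xi^--\hat v\xi^+=\p_g(H_u\xi^+)+v^-\xi^--\hat v\xi^+.
\end{gather}
By~\eqref{eq:Cauchy}, $B^+(\hat v\xi^+)=\nabla(\hat v\xi^+)$. The residue theorem in the exterior gives $B^+(v^-\xi^-)=b(q,\cdot)\xi(q,u)$. Since $\xi^++B^+H_u\xi^+$ does not depend on~$u$, we arrive at
\[
J_u\eta=\p_g(\xi^++B^+H_u\xi^+)+B^+(v^-\xi^-)=b(q,\cdot)\,\xi(q,u).
\]
The map~$J_u$ is linear and injective. Therefore, $\eta=b_u(q,\cdot)\xi(q,u)$ for a scalar section $b_u(q,\cdot)$ with $J_ub_u(q,\cdot)=b(q,\cdot)$. For $p\in O$ this reads
\begin{gather}\label{eq:fabConstructed}
\p_{g(q)}\xi(p)+\sigma v(q,p)\xi'(p)+(\sigma\p_pv+\gamma v)(q,p)\,\xi(p)=b_u(q,p)\xi(q),\qquad b_0=b.
\end{gather}

\subsection{System and its integrability}

Let $\Sigma_u$ be the span of the tensors $\xi(q,u)\otimes g(q,u)$, $q\in O$. By Lemma~\ref{lem:Symbol}(iii), $\dim\Sigma_u\geqslant n+d$ for small~$u$. To prove equality, take distinct points $r_0,\dots,r_{n+d}$ of~$O$. Since $\chi(\cT_u\otimes M_u^{-1})=-n-d$, the sheaf $\cT_u\otimes M_u^{-1}(r_0+\dots+r_{n+d})$ has a section $w\ne0$. Let $\kappa_j/(r_j-p)$ be its principal parts. The components of
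\[
w\,\xi-\sum_j\kappa_j\,v(r_j,\cdot)\,\xi(r_j,u)
\]
belong to $H^0(\cT_u(Q))=0$. Hence not all $\kappa_j$ vanish. Since $w\xi$ has no poles on~$Q$, we also get $\sum_j\kappa_j\xi(r_j,u)\otimes g(r_j,u)=0$. Thus $\dim\Sigma_u=n+d$.

The annihilators of the spaces~$\Sigma_u$ therefore form a holomorphic bundle of rank $2n-d=m$. We define the rows of $A(u,\xi)$ as a basis of this bundle that extends the rows of the given symbol.

For small~$u$, the components of $\xi(\cdot,u)$ have no common zeros, and they map~$X_u$ onto a curve of degree at most $\deg M_u=d$. Hence some nonzero form $P(u,\cdot)$ of degree~$d$ vanishes on $\xi(O,u)$. It is unique up to a factor at $u=0$. By semicontinuity the same holds for small~$u$, and so $P$ can be chosen holomorphic in~$u$. It remains irreducible. The $n\times n$ minors of $A(u,\xi)$ vanish on $\xi(O,u)$ and thus on~$\Gamma_u$. This proves~(I1). The pair $(\xi,g)$ is a frame of the constructed system, and \eqref{eq:fabConstructed} is the equation~\eqref{eq:fab} for it. Hence $f=\sigma v$, and the interaction kernel is~$b$.

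It remains to verify Lemma~\ref{lem:Conditions}(b). Consider pairs $(g,v)$, where $g$ is a vector field on~$U$ and $v$ is a family of sections of $\cT_u(Q)$ with possible additional poles in~$O$. We call a pair \emph{admissible} if $\hat v=v^++\tau^g$ has no poles in the discs. By~\eqref{eq:Acyclic}, an admissible pair without poles in~$O$ is zero. Define the bracket of pairs $(g_1,v_1)$ and $(g_2,v_2)$ as $([g_1,g_2],w)$, where
\[
w^-=\p_{g_1}v_2^--\p_{g_2}v_1^-+[v_1^-,v_2^-].
\]
Using $\p_gE_u=E_u\cL_{\tau^g}$ and $[\tau^{g_1},\tau^{g_2}]=0$, we find
\[
\hat w=E_u^{-1}w^-+\tau^{[g_1,g_2]}=\p_{g_1}\hat v_2-\p_{g_2}\hat v_1+[\hat v_1,\hat v_2].
\]
Hence the bracket of admissible pairs is admissible.

Now put $G_j:=(g(q_j),v(q_j,\cdot))$ and $c:=2\p_pf$. The pair
\[
[G_1,G_2]+f_{12}\p_{q_2}G_2+c_{12}G_2-f_{21}\p_{q_1}G_1-c_{21}G_1
\]
is admissible. Its first component is $S_{12}-S_{21}$, and its second component at $q_3\in O$ is~\eqref{eq:Defect}. By Lemma~\ref{lem:Pole}, the latter has no poles at $q_3=q_2$ and $q_3=q_1$. The pair is therefore zero. This gives (C1) and~(C2), and Lemma~\ref{lem:Pole} gives~(C3). The proofs of Lemma~\ref{lem:Existence} and Theorem~\ref{thm:Main} are complete.

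\section{Lax representations}\label{sec:Lax}

Following~\cite{FK2}, we consider Lax representations of two kinds,
\begin{alignat*}{3}
&\mbox{nonlinear:}\quad&&\psi_t=F(\psi_x,u),\quad\psi_y=G(\psi_x,u),\qquad&&h:=(F,p,G),\quad\theta:=\p_ph,\\
&\mbox{linear:}\quad&&\psi_t=F(p,u)\psi_x,\quad\psi_y=G(p,u)\psi_x,\qquad&&h:=(F,1,G),\quad\theta:=h.
\end{alignat*}
In the first case $p$ stands for~$\psi_x$, and in the second case it is a constant spectral parameter. The covector $h(p,u)$ is defined on a domain in $\CC\times U$. In both cases, the compatibility condition is $\theta\wedge\dd h=0$, where $\dd$ is the differential with respect to $(t,x,y)$ at fixed~$p$.

Such a pair of equations is a \emph{Lax representation} of~\eqref{eq:System} if, for each~$p$, the expression $\theta\wedge\dd h$ is a linear combination of the equations~\eqref{eq:System}, and if
\[
\theta\wedge\p_p\theta\not\equiv0,\qquad \theta\wedge\p_uh\not\equiv0.
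\]
The last conditions say that $(F,G)$ is nonlinear in~$\psi_x$ (resp.\ depends on~$p$) and depends on~$u$. All these requirements are invariant under changes $p\mapsto\tilde p(p,u)$ in the nonlinear case and under rescalings of~$h$ in the linear case. We may therefore drop the normalization of~$h^x$.

\begin{theorem}\label{thm:Lax}
A determined irreducible system has a Lax representation if and only if it is integrable and is not equivalent to a system with constant coefficients. The compatibility conditions of any Lax representation are equivalent to the system.
\end{theorem}

\begin{proof}
{\bf I.} Let the system be integrable and not equivalent to a system with constant coefficients. By Theorem~\ref{thm:Main}, we can take it in the form constructed in Section~\ref{sec:Existence} with $b\ne0$. The tensors $\xi(q)\otimes g(q)$ span the space of first derivatives allowed by the system. Hence it suffices to find~$h$ with $\theta=\xi$ such that
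\begin{gather}\label{eq:LaxCondition}
\p_{g(q)}h(p)=k(q,p)\xi(q)-\tilde f(q,p)\xi(p)
\end{gather}
for some functions $\tilde f$ and $k\not\equiv0$. If $\sigma=0$, then \eqref{eq:fabConstructed} shows that $h=\xi$ gives a linear representation.

Let $\sigma=1$ and $\gamma=0$ on~$O$. Since $H^0(L(-1))=H^1(L(-1))=0$, for $p\in O$ there is a unique section $k_0(\cdot,p)$ of $L(-1)$ whose only pole is $k_0(q,p)=(q-p)^{-1}+O(1)$. Comparing principal parts, we get $b=\p_pk_0$. Put
\[
h(p,u):=\int\xi(p,0)\,\dd p-\frac1{2\pi i}\oint_C(H_u\xi^+)\,k_0(\cdot,p).
\]
Then $\p_ph=\xi(p,0)-B^-H_u\xi^+=\xi(p,u)$. We compute $\p_{g(q)}h(p)$ using~\eqref{eq:Key}. The term with $H_u\eta^+$ is proportional to~$\xi(q)$, the term with $\hat v\xi^+$ vanishes, and the term with $v^-\xi^-$ equals $k_0(q,p)\xi(q)-v(q,p)\xi(p)$. Thus \eqref{eq:LaxCondition} holds, and $k$ has a pole on the diagonal. This gives a nonlinear representation.

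\medskip\noindent{\bf II.} Let a Lax representation be given. Then $\theta\wedge\xi\wedge\p_uh=lA(u,\xi)$ for all covectors~$\xi$, where $l(p,u)$ is a row that is not identically zero. Substituting $\xi=\theta$, we get $lA(u,\theta)=0$. Hence $\theta$ lies on~$\Gamma_u$, which is a special case of the characteristic property of Lax pairs~\cite{CK}. By Lemma~\ref{lem:Symbol}(iii) for the transposed matrix, the rows $l(p,u)$ span~$\CC^n$. This proves the last claim of the theorem.

On a smaller domain we can use $\xi(p,u):=\theta$ in the frame, and \eqref{eq:LaxCondition} holds. Let $L_u$ be the sheaf~\eqref{eq:Resolution} for $A(u,\xi)$. The equality $\xi(p)\wedge\p_{g(q)}h(p)=k(q,p)\,\xi(p)\wedge\xi(q)$ shows that $k(\cdot,p)$ is a nonzero section of $L_u(-1)$ outside~$p$ with at most a simple pole at~$p$. The pole is present, because $H^0(L_u(-1))=0$. After rescaling~$g$, both $k$ and~$\tilde f$ have the form $(q-p)^{-1}+O(1)$. Comparing \eqref{eq:LaxCondition} or its $p$-derivative with~\eqref{eq:fab}, we obtain
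\[
(f,b)=(\tilde f,\p_pk)\ \ \mbox{in the nonlinear case},\qquad (f,b)=(0,k)\ \ \mbox{in the linear case}.
\]
In particular, $b\not\equiv0$, and the system is not equivalent to one with constant coefficients.

To prove (C1), take a fixed line $e\cdot\xi=0$ that meets~$\Gamma_u$ transversally at points $q_1(u),\dots,q_n(u)$. The vector fields $V_i:=g(q_i(u),u)$ are linearly independent, since $H^0(L_u(-1))=0$. Multiplying \eqref{eq:fab} by~$e$, we get $V_iq_j=f_{ij}$ for $i\ne j$, and so $[V_1,V_2]=D_1g_2-D_2g_1$.

Suppose that $q_n$ lies in the domain of~$h$. Put $\rho:=e\cdot h(q_n(u),u)$ in the nonlinear case and $\rho:=q_n(u)$ in the linear case. (Critical values are used as Riemann invariants in the same way in Whitham theory~\cite{Kr}.) In both cases $\p_{g(q)}\rho$ is a nonzero multiple of $k(q,q_n)\,e\cdot\xi(q)$. Hence $\dd\rho\ne0$ and $V_i\rho=0$ for $i<n$, so the distribution $\langle V_1,\dots,V_{n-1}\rangle$ is involutive. This is an analytic condition on the connected manifold of triples $(u,q_n,e)$, and it holds on an open subset. Therefore, it holds everywhere, whichever intersection point is labelled~$q_n$. Intersecting these distributions, we get $[V_1,V_2]\in\langle V_1,V_2\rangle$, which is~(C1).

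In the nonlinear case, $D_jh(q_3)=k_{j3}\xi_j$ for $j=1,2$, and so $\Omega h(q_3)\in\langle\xi_1,\xi_2\rangle$. On the other hand, $\Omega h(q_3)=(\Omega q_3)\xi_3$ by~(C1). Thus $\Omega q_3=0$, which is~(C2). Lemma~\ref{lem:Pole} now gives $c=2\p_pf$ and~(C3).

In the linear case, (C2) is trivial, and hence \eqref{eq:Rauch} holds. Its residue at $q_3=q_2$ gives $c=0$, and (C3) is trivial as well.
\end{proof}

\section{Particular classes and dispersionless Nizhnik equation}\label{sec:Examples}

\begin{corollary}\label{cor:Classes}
{\rm(i)} If $X\simeq\PP^1$, then $\dim\cB=(n-d+2)(d+3)$.

{\rm(ii)} If some $b\in\cB$ has a double pole on the diagonal, then the geometric genus~$\mathsf g$ of~$\Gamma$ is at most $1+n/3$.

{\rm(iii)} A determined integrable system with $n\geqslant4$ and smooth~$\Gamma$ is equivalent to a system with constant coefficients.
\end{corollary}

\begin{proof}
(i) Here $\deg L=n-1$ and $\deg M=d$. Hence $(q-p)^2b$ is an arbitrary polynomial of bidegree at most $(n-d+1,d+2)$.

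(ii) The identity $\sigma vr'\omega=\nabla(rv\omega)-r\nabla(v\omega)$ for $r\in\cO_X$ shows that $v\mapsto\sigma v\p_p$ embeds $\cT$ into the sheaf of derivations of~$\cO_X$. In characteristic zero, derivations extend to the normalization~\cite{Se}. Therefore, $-n=\chi(\cT)\leqslant3-3\mathsf g$.

(iii) Since $\mathsf g=(n-1)(n-2)/2$, item~(ii) gives $\sigma=0$. If $\gamma\ne0$, then $\nabla$ embeds $\cN$ into~$M$ with finite cokernel. As $H^1(\cN)=H^0(L(-1))^*=0$, this implies $H^1(M)=0$. But $H^1(M)$ is dual to $H^0(\cO_\Gamma(n-4))\ne0$. Thus $\gamma=0$ and $b(\cdot,p)\in H^0(L(-1))=0$.
\end{proof}

For conics, item (i) gives $\dim\cB=5n$. This agrees with the dimensions computed in~\cite{BFT} and~\cite{DFKN}, which are $20=5+15$ for $n=3$ and $30=10+20$ for $n=4$. The first summands count the data that fix the equation and its symbol at a point.

We return to~\eqref{eq:dN}. In the variables $(r,\alpha,\beta)=(\varphi_{xy},\varphi_{xx},\varphi_{yy})$, it gives the determined system
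\begin{gather}\label{eq:dNSystem}
r_t=(\alpha r)_x+(\beta r)_y,\quad \alpha_y=r_x,\quad \beta_x=r_y.
\end{gather}
Its dispersion curve is the cubic $\xi^x\xi^y(\xi^t-\alpha\xi^x-\beta\xi^y)=r\big((\xi^x)^3+(\xi^y)^3\big)$. It is irreducible if and only if $r\ne0$, and the solutions with $r\equiv0$ are those called trivial in~\cite{VBP}. We take any point with $r\ne0$ as the base point. The system is integrable by Theorem~\ref{thm:Lax} and~\eqref{eq:dNLax}. In the affine frame,
\begin{gather*}
\xi=\big(\alpha+\beta p+r(p^2+p^{-1}),\,1,\,p\big),\quad g=(1,\,p^{-1},\,p),\\
b=\frac{p(p+q)}{r(q-p)^2},\quad f=\frac{p(p+q)}{r(q-p)},\quad c=\frac{(p+q)^2}{r(q-p)^2}.
\end{gather*}
The factor $p^2q+1$, which corresponds to the third intersection point of the tangent line, cancels in~\eqref{eq:b}, as Lemma~\ref{lem:Necessity} predicts.

The sheaf~$L$ is contained in the direct image of $\cO_{\PP^1}(2)$ and has the same Euler characteristic. Hence they coincide, and $X=\PP^1$. By Theorem~\ref{thm:Main}, the integrable systems with the same symbol as~\eqref{eq:dNSystem} are classified by the twelve-dimensional space of kernels
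\[
b=\frac{\kappa_0(p)+q\kappa_1(p)}{(q-p)^2},\quad \kappa_0,\kappa_1\in\langle p^{-1},1,p,p^2,p^3,p^4\rangle.
\]

\begin{remark}
The following elementary observation shows how many solutions the hydrodynamic reductions provide. For a determined integrable system and $N=(k+1)n$, a single $N$-component reduction realizes the $k$-jet at the origin of every solution with $u(0)=0$. For~\eqref{eq:dNSystem}, $3k+3$ components suffice.

Indeed, take a reduction through $u=0$ and generic points $q_1,\dots,q_N$. No nonzero section of $L(j)$, $j\leqslant k$, vanishes at all these points, so the tensors $g_i\otimes\xi_i^{\otimes j}$ span $H^0(L(j))^*$. By~\eqref{eq:Resolution}, this space contains the difference of the $j$th differentials of any two solutions with the same $(j-1)$-jet. The initial data $R^i(0,x,0)$ for~\eqref{eq:Diagonal} are arbitrary. Changing their $j$th derivatives at $x=0$ preserves the $(j-1)$-jet of~$u$ and adds an arbitrary combination of the above tensors to its $j$th differential. The claim follows by induction on~$j$.
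\end{remark}

\section{Conclusion}

For irreducible systems, the nonlinear conditions of integrability by hydrodynamic reductions reduce to a linear problem on one algebraic curve. The compatibility of two phases forces the interaction kernel to be regular off the diagonal. The compatibility of three phases then determines all higher derivatives of the coefficients and puts no further restriction on the kernel. For determined systems, the same kernel produces the Lax representation. It is nonlinear if the kernel has a double pole on the diagonal, and linear with a spectral parameter if the pole is simple.

The results are local and concern analytic systems. They do not cover reducible or nonreduced dispersion curves or overdetermined systems that violate~(I2), and Theorem~\ref{thm:Lax} is proved only for determined systems.

\end{document}
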